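# Finite generation of cohomology for finite symmetric tensor categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Etingof–Ostrik finite generation conjecture for all finite symmetric tensor categories, allowing coefficients in any finitely generated commutative algebra. We also identify the Balmer spectrum of such a category with the spectrum of its cohomology ring. This gives the tensor product property for support varieties and the classification of thick tensor ideals.

## 1. Introduction

Let $\mathcal C$ be a finite tensor category over an algebraically closed field $k$. Put $H^*(\mathcal C,N)=\operatorname{Ext}^*(\mathbf 1,N)$ and $H^*(\mathcal C)=H^*(\mathcal C,\mathbf 1)$. Etingof and Ostrik [EO, Conjecture 2.18] conjectured that $H^*(\mathcal C)$ is a finitely generated algebra and that each $H^*(\mathcal C,X)$ is a finitely generated module over it.

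For symmetric $\mathcal C$ in characteristic zero, this follows from Deligne's classification of such categories. From now on $k$ has characteristic $p>0$. The main symmetric cases known were:

- finite groups (Golod, Venkov, Evens; see [Ev]);
- finite group schemes (Friedlander–Suslin [FS]);
- finite supergroup schemes (Drupieski [Dr]);
- the higher Verlinde categories $\mathrm{Ver}_{p^n}$ (Benson–Etingof [BE]).

Touzé and van der Kallen [TvdK] proved finite generation with algebra coefficients, their property (CFG), for all reductive groups. The general symmetric case of the Etingof–Ostrik conjecture is recorded as open in [CF]. We prove it, in the (CFG) form.

**Theorem A.** *Let $\mathcal C$ be a finite symmetric tensor category over $k$.*

1. *The algebra $H^*(\mathcal C)$ is finitely generated, and $\operatorname{Ext}^*(X,Y)$ is a finitely generated module over it for all $X,Y\in\mathcal C$.*
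2. *Let $A$ be a finitely generated commutative algebra in $\operatorname{Ind}\mathcal C$ and $N$ a finitely generated $A$-module. Then $H^*(\mathcal C,A)$ is a finitely generated $k$-algebra, and $H^*(\mathcal C,N)$ is a finitely generated module over it.*

In particular, every finite-dimensional triangular Hopf or quasi-Hopf algebra over $k$ has finitely generated cohomology.

For $Y\in D^b(\mathcal C)$, let $\mathsf V(Y)\subset\operatorname{Spec}^hH^*(\mathcal C)$ be the zero set of the annihilator $\operatorname{Ann}(Y)$ of $\operatorname{Ext}^*(Y,Y)$.

**Theorem B.** *For every finite symmetric tensor category $\mathcal C$ over $k$, Balmer's comparison map*
$$\rho:\operatorname{Spc}D^b(\mathcal C)\longrightarrow \operatorname{Spec}^hH^*(\mathcal C)$$
*is a homeomorphism and takes $\operatorname{supp}Y$ to $\mathsf V(Y)$. Consequently $\mathsf V(X\otimes Y)=\mathsf V(X)\cap \mathsf V(Y)$, and the thick tensor ideals of the stable category correspond bijectively to the specialization-closed subsets of $\operatorname{Proj}H^*(\mathcal C)$.*

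This is the symmetric case of the Nakano–Vashaw–Yakimov conjecture [NVY]. Earlier results cover finite groups [BCR], finite group schemes [FP], unipotent finite supergroup schemes [BIKP] and characteristic zero [BPW]. We do not treat either conjecture for non-symmetric categories.

**Method.** Both theorems follow from the injectivity of $\rho$ for a finite group scheme $G$ in $\mathrm{Ver}_{p^n}$ (§3). To each representation $X$ of $G$ we attach a tensor triangulated functor from the derived category of an ordinary general linear group, sending the natural module $V$ to $X$ (§5). The image of a high Frobenius twist $V^{(r)}$ is a complex. The Friedlander–Suslin classes act on its cohomology as the raising operators of $SL_2$ (§4). A variant of Deligne's Lefschetz criterion [D1] then splits this complex over the identity component of $G$ (§6). The splitting lets us descend injectivity of $\rho$ from ordinary stacks (§7).

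## 2. Preliminaries

### 2.1. Three recent results

Besides older results, which are stated where they are used, we rely on the following theorems from 2026 preprints.

**(I)** (Coulembier–Flake [CF]; see also [OA].) Every finite symmetric tensor category over $k$ has an exact symmetric tensor functor to some $\mathrm{Ver}_{p^n}$.

**(II)** (Coulembier–Flake–Newton–Ostrik [CFNO, §4].) In $\mathrm{Ver}_{p^n}$, every simple object $L\not\cong\mathbf 1$ has $\operatorname{Sym}^dL=0$ for some $d$. Every non-split monomorphism $\mathbf 1\to Y$ in $\mathrm{Ver}_{p^n}$ induces the zero map $\mathbf 1\to\operatorname{Sym}^dY$ for some $d$. In any finite symmetric tensor category, a finitely generated commutative ind-algebra $A$ is a finite module over $\operatorname{Hom}(\mathbf 1,A)$, which is a finitely generated $k$-algebra.

**(III)** (Lau [La, Theorem A].) If an algebraic stack $\mathcal Y$ has a finite locally free cover by an affine scheme, then the comparison map of $\operatorname{Perf}(\mathcal Y)$ is a homeomorphism.

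### 2.2. Tensor triangular geometry

A *tt-category* is a small, idempotent-complete, stable symmetric monoidal $\infty$-category in which all objects are dualizable. Hom groups are taken in the homotopy category. Quotients and localizations are idempotent-completed. We write $D^b(L)$ for $D^b(\operatorname{Rep}L)$, where representations have finite length.

The space $\operatorname{Spc}\mathcal T$ consists of the prime thick tensor ideals, and $\operatorname{supp}Y=\{\mathfrak p:Y\notin\mathfrak p\}$. We use these facts from [B1] and [B3, Theorems 1.3 and 1.7].

- Supports form a basis of closed sets, and their complements are quasi-compact.
- One has $\operatorname{supp}Y\subset\operatorname{supp}Z$ if and only if $Y$ lies in the thick tensor ideal generated by $Z$.
- A tensor-multiplicative set of nonzero objects is disjoint from some prime.
- A faithful tt-functor induces a surjection on spectra.
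- If a tt-functor has a right adjoint $U$, then the image of the map on spectra is $\operatorname{supp}U(\mathbf 1)$.

Let $u$ be an invertible object with *trivial symmetry*, meaning that the symmetry of $u\otimes u$ is the identity. Put $\operatorname{Hom}^\bullet(Y,Z)=\bigoplus_d\operatorname{Hom}(Y,Z\otimes u^d)$. The graded ring $\operatorname{End}^\bullet(\mathbf 1)$ is commutative. By [B2] there is a natural continuous map $\rho_u$ from $\operatorname{Spc}\mathcal T$ to its homogeneous spectrum. A homogeneous element $f$ lies in $\rho_u(\mathfrak p)$ exactly when $\operatorname{cone}(f)\notin\mathfrak p$. Inverting homogeneous elements gives a tt-category whose groups $\operatorname{Hom}^\bullet$ are the corresponding localizations.

For $u=\mathbf 1[2]$ we write $\rho$. Homogeneous primes are determined by their even parts, so we may take the target of $\rho$ to be the spectrum of the full cohomology ring. For the same reason, $\rho_u$ and $\rho$ have the same fibres when $u^2\cong\mathbf 1[-2]$.

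For homogeneous elements $\zeta=(\zeta_1,\dots,\zeta_m)$, put $\operatorname{Kos}(\zeta)=\bigotimes_i\operatorname{cone}(\zeta_i)$.

### 2.3. Base change and descent

For a commutative algebra $R=\operatorname{colim}R_i$ in $\operatorname{Ind}\mathcal T$, with $R_i\in\mathcal T$, let $\operatorname{Perf}(R)$ be the tt-category of compact $R$-modules. For $Y,Z\in\mathcal T$ we have
$$\operatorname{Hom}_R(R\otimes Y,R\otimes Z)=\operatorname{colim}_i\operatorname{Hom}(Y,R_i\otimes Z).\tag{1}$$

Let $L$ be a linear algebraic group and $\mathcal O$ a commutative $L$-algebra. Suppose that, as a module, $\mathcal O$ is the colimit of a sequence $k\to N_1\to N_2\to\cdots$ in $\operatorname{Rep}L$, beginning with the unit. Let $\mathcal K(\mathcal O)\subset\operatorname{Perf}([\operatorname{Spec}\mathcal O/L])$ be the thick subcategory generated by the pullbacks $\mathcal O\otimes Y$ for $Y\in D^b(L)$.

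**Lemma 2.1.** *Let $\Psi:D^b(L)\to\mathcal T$ be a tt-functor. Then $R=\operatorname{colim}\Psi(N_i)$ is a commutative algebra in $\operatorname{Ind}\mathcal T$. There is a tt-functor $\Phi:\mathcal K(\mathcal O)\to\operatorname{Perf}(R)$ with $\Phi(\mathcal O\otimes Y)\cong R\otimes\Psi(Y)$, naturally in $Y$.*

*Proof.* The functor $\operatorname{Ind}D^b(L)\to\operatorname{Ind}\mathcal K(\mathcal O)$ takes a set of dualizable compact generators to another such set. Its right adjoint $U$ therefore preserves colimits, is conservative, and satisfies the projection formula. By [MNN, Proposition 5.29], the target is the category of modules over the commutative algebra $U(\mathbf 1)$. For $Y\in D^b(L)$,
$$\operatorname{RHom}(Y,U(\mathbf 1))=\operatorname{RHom}_L(Y,\mathcal O)=\operatorname{colim}\operatorname{RHom}_L(Y,N_i).$$
Thus $U(\mathbf 1)=\operatorname{colim}N_i$. Apply $\operatorname{Ind}\Psi$ to this algebra and its modules. ∎

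**Lemma 2.2.** *Let $u\in\mathcal T$ be invertible with trivial symmetry. Let $R$ be a commutative algebra in $\operatorname{Ind}\mathcal T$ that is the colimit of a sequence $\mathbf 1\to R_1\to R_2\to\cdots$, beginning with the unit. Suppose that each $R_i$ is a finite sum of powers of $u$, and that each $\mathbf 1\to R_i$ is a split monomorphism.*

*If $\rho_u(\mathfrak p_1)=\rho_u(\mathfrak p_2)$, then $\mathfrak p_1,\mathfrak p_2$ lift to primes $\mathfrak q_1,\mathfrak q_2$ of $\operatorname{Perf}(R)$ with $\rho_u(\mathfrak q_1)=\rho_u(\mathfrak q_2)$.*

*Proof.* Put $B=\operatorname{End}^\bullet(\mathbf 1)$, $B'=\operatorname{End}_R^\bullet(R)$ and $\mathfrak a=\rho_u(\mathfrak p_i)$. By (1), the map $B\to B'$ is a filtered colimit of split inclusions of $B$ into graded free modules. It is therefore faithfully flat. Choose a homogeneous prime $\mathfrak b\subset B'$ that is minimal among those lying over $\mathfrak a$.

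Let $\mathfrak p$ be either $\mathfrak p_i$. Form the category of compact modules over the image of $R$ in $\operatorname{Ind}(\mathcal T/\mathfrak p)$, and invert the homogeneous elements of $B'\setminus\mathfrak b$. Call the result $\mathcal D$. By (1) and the form of the $R_i$, every $Y\in\mathcal T$ satisfies
$$\operatorname{End}^\bullet_{\mathcal D}(R\otimes Y)=\operatorname{End}^\bullet_{\mathcal T/\mathfrak p}(Y)\otimes_{B_{\mathfrak a}}B'_{\mathfrak b},$$
where the localizations are homogeneous. The map $B_{\mathfrak a}\to B'_{\mathfrak b}$ is flat and graded local, so it kills no nonzero graded module. Hence the kernel of $\mathcal T\to\mathcal D$ is exactly $\mathfrak p$.

Choose a prime of $\mathcal D$ that avoids the images of all objects outside $\mathfrak p$, and let $\mathfrak q$ be its preimage in $\operatorname{Perf}(R)$. Then $\mathfrak q$ lifts $\mathfrak p$. The prime $\rho_u(\mathfrak q)$ lies over $\mathfrak a$ and is contained in $\mathfrak b$. By minimality it equals $\mathfrak b$. ∎

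## 3. Reduction to an injectivity statement

**Proposition 3.1.** *If $\rho$ is injective for $D^b(\mathcal C)$, then Theorems A and B hold for $\mathcal C$.*

*Proof.* Let $P$ be a projective generator. If $Y\ne0$, then $Y\otimes P$ has projective cohomology, so it is a nonzero sum of shifts of projectives. For any nonzero projective $P'$, the map $P'^*\otimes P'\otimes P\to P$ is a split epimorphism. Hence every nonzero thick tensor ideal contains $P$.

The zero ideal is prime. Thus $\operatorname{supp}P=\{(0)\}$, and $\rho((0))=H^{>0}(\mathcal C)$. By injectivity, every other prime contains the cone of some class of positive even degree. The complement of $\operatorname{supp}P$ is quasi-compact, so finitely many such classes $\zeta_1,\dots,\zeta_m$ suffice. Then $\operatorname{Kos}(\zeta)$ lies in the ideal generated by $P$, which consists of the perfect complexes.

Let $A$ and $N$ be as in Theorem A(2), and put $Z=\operatorname{Hom}(\mathbf 1,A)$. By (II), $Z$ is finitely generated and $\operatorname{Hom}(P,N)$ is a finite $Z$-module. Consider the bounded-below graded modules
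$$h_j=H^*(\mathcal C,N\otimes\operatorname{Kos}(\zeta_1,\dots,\zeta_j))$$
over the Noetherian polynomial ring $Z[\zeta_1,\dots,\zeta_m]$. Since the dual of $\operatorname{Kos}(\zeta)$ is perfect, $h_m$ is finite over $Z$. The long exact sequence of a cone embeds $h_{j-1}/\zeta_jh_{j-1}$ in a shift of $h_j$. By graded Nakayama and descending induction, $h_0=H^*(\mathcal C,N)$ is finite over $Z[\zeta_1,\dots,\zeta_m]$. This proves A(2). Taking $A=\mathbf 1$ and $N=X^*\otimes Y$ gives A(1).

For Theorem B, the inclusion $\rho(\operatorname{supp}Y)\subset \mathsf V(Y)$ is immediate. Let $\mathfrak a\in \mathsf V(Y)$, and choose homogeneous generators $\eta$ of its even part. Nakayama's lemma gives $\operatorname{Ext}^*(Y,Y\otimes\operatorname{Kos}(\eta))_{\mathfrak a}\neq0$. Thus $Y\otimes\operatorname{Kos}(\eta)$ avoids some prime of the category localized at $\mathfrak a$. This gives $\mathfrak p\in\operatorname{supp}Y$ with $\rho(\mathfrak p)=\mathfrak a$.

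So $\rho(\operatorname{supp}Y)=\mathsf V(Y)$. In particular, $\rho$ is a continuous bijection taking a basis of closed sets to closed sets, and hence is a homeomorphism. The remaining assertions follow from [B1]. ∎

Fix $\mathcal V=\mathrm{Ver}_{p^n}$. A *finite group scheme* $G$ in $\mathcal V$ is given by a commutative Hopf algebra $O\in\mathcal V$, and $\operatorname{Rep}G$ is its category of comodules in $\mathcal V$. We write $\omega:\operatorname{Rep}G\to\mathcal V$ for the forgetful functor. We regard objects of $\mathcal V$ as trivial representations.

**Lemma 3.2.** *One has $G=G^\circ\rtimes\Gamma$, where $\Gamma$ is an ordinary finite group and the coordinate algebra of $G^\circ$ has nilpotent augmentation ideal.*

*Proof.* Decompose $O$ using the idempotents of $\operatorname{Hom}(\mathbf 1,O)$. Let $O'$ be a factor with $\operatorname{Hom}(\mathbf 1,O')$ local, and let $\mathfrak m\subset O'$ be a maximal ideal. By (II), the graded algebra $\operatorname{Sym}\mathfrak m$ is finite over its invariants. Hence some power of $\mathfrak m$ lies in $\operatorname{Hom}(\mathbf 1,\mathfrak m)O'$. This ideal is nilpotent, so $\mathfrak m$ is nilpotent.

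The simple algebra $O'/\mathfrak m$ has no nonzero nilpotent ideal. By (II), its socle is a sum of copies of $\mathbf 1$, and its unit map splits. Its invariants form a field, which must be $k$. Thus $O'/\mathfrak m=\mathbf 1$.

It follows that the idempotents of $O$ span a Hopf subalgebra $k^\Gamma$, which maps isomorphically onto the quotient of $O$ by its largest nilpotent ideal. This gives the decomposition. ∎

The rest of the paper proves the following.

**Theorem C.** *For every finite group scheme $G$ in $\mathcal V$, the map $\rho$ is injective for $D^b(G)$.*

*Theorem C implies Theorems A and B.* By (I), for some $n$ there is a tensor functor $\mathcal C\boxtimes\mathcal V\to\mathcal V$ that is the identity on $\mathcal V$. Relative Tannakian reconstruction [D2, §8] gives $\mathcal C\boxtimes\mathcal V\simeq\operatorname{Rep}G$. The group scheme $G$ is finite because the right adjoint of this functor preserves finite length. By Theorem C and Proposition 3.1, Theorem B holds for $\mathcal C\boxtimes\mathcal V$.

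By the Künneth formula, $D^b(\mathcal C)\to D^b(\mathcal C\boxtimes\mathcal V)$ is faithful, and $\operatorname{Ann}(Y\boxtimes\mathbf 1)=\operatorname{Ann}(Y)\otimes H^*(\mathcal V)$. Any prime $\mathfrak p$ of $D^b(\mathcal C)$ therefore lifts. Applying Theorem B to a lift shows that $Y\notin\mathfrak p$ if and only if $\operatorname{Ann}(Y)\subset\rho(\mathfrak p)$. So $\rho$ is injective for $\mathcal C$, and Proposition 3.1 applies. ∎

## 4. Frobenius twists and the Verlinde category

We use standard facts about reductive groups from [J]. For $L=SL_2$ or $L=GL_N$ one has $D^b(L)=K^b(\operatorname{Tilt}L)$. Let $St_s$ be the $s$-th Steinberg module. By Kempf vanishing, its tensor product with any fixed module is tilting for large $s$. In particular:

**(St)** Any short exact sequence in $\operatorname{Rep}L$ splits after tensoring with $St_s$ for large $s$.

Write $L(m)$ and $T(m)$ for the simple and indecomposable tilting $SL_2$-modules. The construction of $\mathcal V$ in [BEO, Co] gives a full symmetric monoidal functor $\operatorname{Tilt}SL_2\to\mathcal V$. It kills $T(m)$ exactly when $m\ge p^n-1$, and it takes
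$$Q=\bigoplus_{p^{n-1}-1\le m\le p^n-2}T(m)$$
to a projective generator. It extends to a tt-functor
$$F:D^b(SL_2)\longrightarrow D^b(\mathcal V).$$

Call an $SL_2$-module *admissible* if it is the image of a map $Q^{\oplus a}\to Q^{\oplus b}$. Admissible modules are closed under sums and duals. The next lemma is close to results in [BEO, Ne].

**Lemma 4.1.**

1. *If $T$ is tilting and $i<n$, then $F(T^{(i)})\in\mathcal V$.*
2. *The functor $F$ restricts to an exact functor from the modules with all weights less than $p^n$ to $\mathcal V$.*
3. *Every object of $\mathcal V$ is isomorphic to $F(M)$ for some admissible $M$.*

*Proof.* Donkin's formula says that $St_i\otimes T(m)^{(i)}=T(p^i(m+1)-1)$. So
$$St_{n-1}\otimes T^{(i)}=St_i\otimes(St_{n-1-i}\otimes T)^{(i)}$$
is tilting. Tensoring with the nonzero object $F(St_{n-1})$ is exact and faithful, which proves (1). By Steinberg's tensor product theorem, $F(L(m))\in\mathcal V$ for $m<p^n$, which proves (2). Every object of $\mathcal V$ is the image of a map between sums of copies of $F(Q)$. So (3) follows from fullness and (2). ∎

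We regard the total cohomology of a complex as a complex with zero differential. The weight spaces of a module $N$ are denoted $N_w$.

**Lemma 4.2.** *There is $\Pi\in\mathcal V$ with $\Pi^2\cong\mathbf 1$ such that $\Theta=\Pi[-1]$ has trivial symmetry. For $r\ge n$ and $N\in\operatorname{Rep}SL_2$ there are natural monoidal isomorphisms*
$$H^*F(N^{(r)})\cong\bigoplus_w (N_w)^{(r)}\otimes\Theta^{p^{r-n}w}.\tag{2}$$

*Proof.* Put $\Pi=F(L(p-2)^{(n-1)})$. By Donkin's formula, $F(T(m)^{(n-1)})=0$ for $m\ge p-1$. The module $L(p-2)^{\otimes2}$ is a sum of $k$ and such modules $T(m)$. Hence $\Pi^2\cong\mathbf 1$.

The module $L(1)^{(1)}$ is quasi-isomorphic to the complex
$$L(p-2)\to T(p)\to L(p-2)$$
in degrees $-1,0,1$. Twist $n-1$ times and apply $F$. This gives
$$H^*F(L(1)^{(n)})=\Theta^{-1}\oplus\Theta .$$
The symmetry of $\Theta$ is the sign $\dim\Theta$. Taking categorical dimensions gives $2=2\dim\Theta$, so this sign is $1$ for odd $p$. For $p=2$ it is automatically $1$. Thus the sums of powers of $\Theta$, as graded objects of $\mathcal V$, form a copy of the category of graded vector spaces with the unsigned symmetry.

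The functor $U(N)=H^*F(N^{(n)})$ is symmetric monoidal. Each $T(m)$ occurs once in $L(1)^{\otimes m}$, and the other summands have smaller highest weight. By induction, $U(T(m))$ is a graded vector space of dimension $\dim_k T(m)$. In particular $U(St_s)\ne0$.

By (St), the connecting map of any short exact sequence vanishes after tensoring with some $U(St_s)$. It is therefore zero, and $U$ is exact. Every module is a subquotient of a tilting module, so $U$ takes values in graded vector spaces.

Hence $U$ is a Frobenius-semilinear fibre functor. As $k$ is algebraically closed, it is isomorphic to $N\mapsto N^{(n)}$. Its grading is a cocharacter of $SL_2$. The value on $L(1)$ shows that this cocharacter is conjugate to the standard one. This proves (2) for $r=n$. For general $r$, apply that case to $N^{(r-n)}$. ∎

**Lemma 4.3.** *If $M$ is admissible, $r\ge1$ and $q=p^r$, then $H^iF(M^{(r)})=0$ for $i\ge q-1$.*

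*Proof.* Let $N$ have all weights less than $p^n$. The composition factors of $N^{(r)}$ have the form $L(a)\otimes L(b)^{(n)}$ with $a<p^n$ and $b\le q-1$. By Lemmas 4.1 and 4.2, $F(N^{(r)})$ lies in degrees at most $q-1$.

So $N\mapsto H^{q-1}F(N^{(r)})$ is right exact on these modules, and it suffices to show that it vanishes on $Q$. If $r<n$, then $F(Q^{(r)})$ lies in degree $0<q-1$. If $r\ge n$, it lies in degrees at most $p^{r-n}(p^n-2)\le q-2$. ∎

### The Friedlander–Suslin classes

Let $\mathcal P_d$ be the category of strict polynomial functors of degree $d$. Let $I^{(r)}\in\mathcal P_q$ be the Frobenius twist, where $q=p^r$. We use three facts.

**(FS1)** [FS, Theorem 4.5] The space $\operatorname{Ext}^i(I^{(r)},I^{(r)})$ is one-dimensional for $i=0,2,\dots,2q-2$ and is zero otherwise.

**(FS2)** [SFB, §§3–4] It has a basis $e(j)$, $0\le j<q$, with $e(j)$ of degree $2j$ and $e(0)=1$, whose evaluations $e(j)_N:N^{(r)}\to N^{(r)}[2j]$ on representations satisfy
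$$e(j)_{N\otimes N'}=\sum_{a+b=j}e(a)_N\otimes e(b)_{N'}.$$

**(FS3)** [FS, Theorem 1.5] On the $r$-th Frobenius kernel $K$ of $SL_2$, the module $L(1)^{(r)}$ is trivial. So each $e(j)_{L(1)}$ is a matrix over $H^*(K,k)$. For every finite-dimensional $K$-module $N$, the module $H^*(K,N)$ is finite over the algebra generated by the entries of these matrices with $j>0$.

Let $E_a$ be the $a$-th divided power of the raising operator of $SL_2$. Through (2), we regard $H^*F(N^{(r)})$ as the vector space $N^{(r)}$. On this space, $E_a$ denotes the twist of the operator $E_a$ on $N$.

**Lemma 4.4.** *For each $r\ge n$ there is $c\in k^\times$ such that $e(ap^{r-n})$ acts on $H^*F(N^{(r)})$ as $c^aE_a$, for all $N$ and all $a<p^n$.*

*Proof.* By (FS2), $\sum_je(j)t^j$ is a tensor automorphism of the fibre functor over $k[t]/(t^q)$. It is therefore a point of $SL_2(k[t]/(t^q))$. For degree reasons, its action for $N=L(1)$ is $1+ct^{p^{r-n}}E_1$ for some $c\in k$. This gives the formula. It remains to show that $c\ne0$.

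Apply Lemma 2.1 to $F$ and $\mathcal O=k[SL_2/K]=k[SL_2]^{(r)}$. All simple $K$-modules extend to $SL_2$, so $\mathcal K(\mathcal O)=D^b(K)$. We obtain a functor $\Phi:D^b(K)\to\operatorname{Perf}(R)$. Let $P\ne0$ be projective in $\mathcal V$. By (2), the unit of $R$ is injective on cohomology at every finite stage. So $R\otimes P\ne0$ by (1).

Suppose that $c=0$. Then $F(e(j)_{L(1)})$ is zero on cohomology for all $j>0$. The complex $F(L(1)^{(r)})\otimes P$ has projective cohomology, so $F(e(j)_{L(1)})\otimes P=0$. Hence the matrix entries $\zeta$ in (FS3) all act by zero on $R\otimes P$. It follows that $\Phi(\operatorname{Kos}(\zeta))\otimes P$ is a nonzero sum of shifts of $R\otimes P$.

On the other hand, (FS3) implies that $\operatorname{Ext}_K^*(\operatorname{Kos}(\zeta),N)$ is finite-dimensional for every $N$. So $\operatorname{Kos}(\zeta)$ is a perfect complex, and lies in the ideal generated by the projective $K$-module $St_r$. But $\Phi(St_r)=R\otimes F(St_r)=0$, because $r\ge n$. This is a contradiction. ∎

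**Proposition 4.5 (Lefschetz property).** *Let $M$ be admissible and $r\ge n$. A linear endomorphism of the graded vector space $H^*F(M^{(r)})$ that has negative degree and commutes with all $e(j)$ is zero.*

*Proof.* By Lemma 4.4, we must show that no nonzero vector of negative weight in $\operatorname{End}_k(M)$ is killed by $E_1,\dots,E_{p^n-1}$. Since $M$ is admissible, $\operatorname{End}_k(M)$ embeds in a sum of copies of $Q^*\otimes Q$. It therefore suffices to treat $T(m)$ with $m\le2p^n-4$.

If $m<p^n$, then $E_a=0$ on $T(m)$ for $a\ge p^n$. So a vector of the stated kind is a highest weight vector, and its weight is nonnegative.

If $m\ge p^n$, then $T(m)$ is a summand of $St_n\otimes L(1)^{\otimes(m-p^n+1)}$. It is therefore free over the local algebra spanned by $E_0,\dots,E_{p^n-1}$, whose socle is spanned by $E_{p^n-1}$. The vectors in question then lie in $E_{p^n-1}T(m)$. Their weights are at least $2(p^n-1)-m>0$. ∎

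## 5. A functor from the general linear group

Let $\mathcal A_d\subset\mathcal P_d$ consist of the sums of summands of the functors $\Lambda^\lambda=\bigotimes_i\Lambda^{\lambda_i}$. The antisymmetrizer $a_\lambda\in kS_d$ of the Young subgroup factors as
$$\otimes^d\xrightarrow{\ \pi\ }\Lambda^\lambda\xrightarrow{\ \iota\ }\otimes^d .$$
For an object $Y$ of a symmetric tensor category, define $\Lambda^\lambda(Y)$ to be the image of $a_\lambda$ on $Y^{\otimes d}$.

The functor $\otimes^d$ is projective and injective, with endomorphism ring $kS_d$. So for any $f:\Lambda^\lambda\to\Lambda^\mu$, the element $\iota f\pi$ lies in $a_\mu kS_d\cap kS_da_\lambda$. It therefore induces a map $\Lambda^\lambda(Y)\to\Lambda^\mu(Y)$. This defines $D(Y)$ for every $D\in\mathcal A_d$, functorially in $D$ and compatibly with tensor products. The construction is functorial in the $S_d$-object $Y^{\otimes d}$, and it commutes with exact linear functors.

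**Lemma 5.1.** *Let $q=p^r$ with $r\geq1$. In $D^b(\mathcal P_q)$, the functor $I^{(r)}$ is isomorphic to a bounded complex $C$ in $\mathcal A_q$ with the following properties: $C^i=0$ for $i>q-1$; the functor $\Lambda^q$ is a summand of $C^{q-1}$; and all components $\Lambda^q\to\Lambda^q$ of the differential vanish.*

*Proof.* The category $\mathcal P_q$ has global dimension $2q-2$ [To]. Let $J$ be the minimal injective resolution of $I^{(r)}$. Its terms are sums of summands of products $S^\lambda$ of symmetric powers. The injective hull of the simple functor $I^{(r)}$ is $S^q$. By (FS1), $S^q$ occurs in $J^{2q-2}$. By minimality, all components $S^q\to S^q$ vanish.

Ringel duality is an autoequivalence of $D^b(\mathcal P_q)$ that takes $S^\lambda$ to $\Lambda^\lambda$ and $I^{(r)}$ to $I^{(r)}[1-q]$ [Ch, Tz]. Apply it to $J$ and shift by $q-1$. ∎

**Proposition 5.2.** *Let $M$ be admissible. Then $F(D(M))\cong D(FM)$ for $D\in\mathcal A_d$, naturally in $D$ and compatibly with tensor products.*

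*Proof.* It suffices to prove that $F(\Lambda^dM)\in\mathcal V$, that $F(\pi)$ is an epimorphism, and that $F(\iota)$ is a monomorphism. These statements identify $F(\Lambda^\lambda M)$ with the image of $a_\lambda$, compatibly with the maps defined above. We use induction on $d$, for all admissible $M$ at once. The case $d\le 1$ is clear.

Suppose $d$ is not a power of $p$. Then $\binom da\ne0$ in $k$ for some $0<a<d$. The multiplication $\Lambda^a\otimes\Lambda^{d-a}\to\Lambda^d$ is then a split epimorphism, and the comultiplication is a split monomorphism. The claims follow by induction.

Now let $d=q=p^r$, and take $C$ from Lemma 5.1. Choose $t\ge0$ such that $F(\Lambda^qM)$ lies in degrees at most $t$. By induction, every other indecomposable summand of a term of $C$ gives an object of $\mathcal V$. Consider the spectral sequence
$$H^bF(C^a(M))\Rightarrow H^{a+b}F(M^{(r)}).$$
Its corner $(a,b)=(q-1,t)$ gives
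$$\operatorname{coker}\bigl(H^tF(C^{q-2}(M))\to H^tF(C^{q-1}(M))\bigr)=H^{q-1+t}F(M^{(r)}).$$
The right side is zero by Lemma 4.3. Project onto a summand $\Lambda^q$ of $C^{q-1}$. We find that $H^tF(\Lambda^qM)$ is the sum of the images of objects $H^tF(\Lambda^\lambda M)$ under natural maps $\Lambda^\lambda\to\Lambda^q$, where $\lambda$ has at least two nonzero parts.

For $t>0$ these objects vanish. Decreasing $t$, we conclude that $F(\Lambda^qM)$ lies in degrees at most $0$. For $t=0$ these objects are quotients of $F(M^{\otimes q})$. Since $\operatorname{Hom}(\otimes^q,\Lambda^q)=k\pi$, the map $H^0F(\pi)$ is an epimorphism.

Finally, apply this conclusion to $M^*$ and dualize. It follows that $F(\Lambda^qM)$ lies in degrees at least $0$, and that $H^0F(\iota)$ is a monomorphism. ∎

Let $G=G^\circ\rtimes\Gamma$ be a finite group scheme in $\mathcal V$, and let $0\ne X\in\operatorname{Rep}G$. Choose an admissible $M$ with $FM\cong\omega X$. Let $GL=GL(M)$ be the ordinary general linear group of the vector space $M$, and let $V$ be its natural module. Write $\operatorname{res}$ for restriction along $SL_2\to GL$.

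**Proposition 5.3.** *There is a tt-functor $\Psi:D^b(GL)\to D^b(G)$ such that $\Psi(D(V))=D(X)$, naturally in $D\in\mathcal A_d$, and $\omega\Psi\cong F\circ\operatorname{res}$. In particular $\Psi(V)=X$.*

*Proof.* The category $\operatorname{Tilt}GL$ is generated by the modules $\Lambda^iV$ and $\det^{-1}$ under tensor products, sums and summands. Moreover, evaluation $\mathcal A_d\to\operatorname{Tilt}GL$ is full ([Do]; see also [BEEO, Theorem 4.14]).

By Proposition 5.2, $F\circ\operatorname{res}$ maps $\operatorname{Tilt}GL$ into $\mathcal V$. It takes $\Lambda^iV$ to $\omega\Lambda^i(X)$, and we give this object the $G$-action of $\Lambda^i(X)$. We give the image of $\det^{-1}$ the action dual to that on the top exterior power. We give tensor products the tensor product action.

Every morphism between tensor products of the generators is sent to a $G$-equivariant map. To check this, we may tensor with a power of $\det$ and so reduce to a map $\Lambda^\lambda V\to\Lambda^\mu V$. Such a map is zero or comes from some $\mathcal A_d$. Its image is then induced by an element of $kS_d$ acting on $X^{\otimes d}$, so it is equivariant.

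We have lifted $F\circ\operatorname{res}$ to a symmetric monoidal functor $\operatorname{Tilt}GL\to\operatorname{Rep}G$. Define $\Psi$ by applying it to bounded complexes. Exact functors from the stable $\infty$-category $K^b(\operatorname{Tilt}GL)$ are determined by their restrictions to $\operatorname{Tilt}GL$ [BCKW, §7.4]. The restrictions of $\omega\Psi$ and $F\circ\operatorname{res}$ take values in the ordinary category $\mathcal V$, where they agree. ∎

## 6. The splitting theorem

Keep this notation. Let $\Psi^\circ$ be the composite of $\Psi$ with restriction to $G^\circ$. Let $O^\circ$ be the coordinate algebra of $G^\circ$ and $\mathfrak m$ its augmentation ideal. Fix $r\ge n$ such that $\mathfrak m^q=0$, where $q=p^r$.

**Theorem 6.1.** *The object $W=\Psi^\circ(V^{(r)})$ of $D^b(G^\circ)$ is a direct sum of powers of $\Theta$.*

*Proof.* **Step 1: $G^\circ$ acts trivially on $H^*W$.** We have $W=C(X)$, with $C$ as in Lemma 5.1. For $Y\in\mathcal V$ put $h(Y)=H^*C(Y)$.

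An $O^\circ$-linear map $f:O^\circ\otimes Y\to O^\circ\otimes Y'$ has an $S_q$-equivariant $q$-th tensor power over $O^\circ$. This induces a map
$$h(f):O^\circ\otimes h(Y)\to O^\circ\otimes h(Y'),$$
functorially in $f$.

Take $Y=\omega X$. The canonical map $h(Y)\oplus h(Y)\to h(Y\oplus Y)$ is a split monomorphism. By Proposition 5.2, applied to $M$ and to $M\oplus M$, the two sides have the same length. So this map is an isomorphism. The sum of two endomorphisms can be expressed through the diagonal and the codiagonal. Therefore $h$ is additive on endomorphisms of $O^\circ\otimes Y$.

Let $g$ be the automorphism of $O^\circ\otimes Y$ that defines the $G^\circ$-action. The action on $H^*W$ is then defined by $h(g)$. The image of $g-1$ lies in $\mathfrak m\otimes Y$, so its $q$-th tensor power is zero. Hence
$$h(g)=h(1)+h(g-1)=1.$$

**Step 2: degeneration.** By Step 1, Proposition 5.3 and Lemma 4.2, we have $H^bW=U^b\otimes\Pi^b$. Here $U=\bigoplus U^b$ is the graded vector space $H^*F(M^{(r)})$. The maps $\Psi^\circ(e(j)_V):W\to W[2j]$ induce on $U$ the operators of Proposition 4.5.

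For $Y\in\{\mathbf 1,\Pi\}$, consider the spectral sequence
$$\mathsf E_2^{a,b}(Y)=\operatorname{Ext}^a_{G^\circ}(Y,\Pi^b)\otimes U^b\ \Rightarrow\ \operatorname{Hom}(Y,W[a+b]).$$
Its differentials commute with the $e(j)$. They are also compatible with precomposition by Ext classes between $\mathbf 1$ and $\Pi$.

Let $m\geq 2$, and suppose that $d_2,\dots,d_{m-1}$ vanish for both choices of $Y$. Fix $\epsilon\in\{0,1\}$. For $Y=\Pi^\epsilon$ and $b\equiv\epsilon \pmod 2$, the differential on the column $a=0$ is a map
$$d_m:U^b\longrightarrow\operatorname{Ext}^m_{G^\circ}(\Pi^\epsilon,\Pi^{\epsilon-m+1})\otimes U^{b-m+1}.$$
Compose it with any linear functional on this Ext group, and extend by zero to the degrees $b$ of the other parity. The result is an endomorphism of $U$ of degree $1-m<0$. It commutes with all $e(j)$, since these have even degree. By Proposition 4.5 it is zero.

Thus $d_m$ vanishes on $\mathsf E_m^{0,b}(\Pi^b)$ for every $b$. These groups generate the $m$-th page of both spectral sequences under precomposition. So $d_m=0$, and by induction both spectral sequences degenerate.

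Each inclusion of a summand $\Pi^b\to H^bW$ therefore lifts to a map $\Theta^b\to W$. The sum of these lifts is an isomorphism on cohomology. ∎

**Corollary 6.2.** *The regular module $k[GL]$ is the colimit of a sequence $k\to S_1\to S_2\to\cdots$ in $\operatorname{Rep}GL$, beginning with the unit, such that each $\Psi^\circ(S_i^{(r)})$ is a sum of powers of $\Theta$ and each map $\mathbf 1\to\Psi^\circ(S_i^{(r)})$ is a split monomorphism.*

*Proof.* Let $\mathcal S$ consist of the sums of summands of the modules $V^{\otimes a}\otimes V^{*\otimes b}$. By Theorem 6.1 and the Krull–Schmidt theorem, $\Psi^\circ(S^{(r)})$ is a sum of powers of $\Theta$ for every $S\in\mathcal S$.

An indecomposable tilting module whose highest weight is a $p$-regular partition is a summand of a tensor power of $V$ [Ma]. The highest weight $(p^s-1)(\dim V-1,\dots,1,0)$ of $St_s$ has distinct parts, so $St_s\in\mathcal S$.

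Any module $N$ is a subquotient of an object of $\mathcal S$. By (St), we get $N\otimes St_s\in\mathcal S$ for large $s$. Thus $N$ embeds in the object $N\otimes St_s\otimes St_s^*$ of $\mathcal S$.

The module $k[GL]$ is injective. We can therefore exhaust it by finite-dimensional submodules $k\subset N_1\subset N_2\subset\cdots$ whose inclusions factor as $N_i\hookrightarrow S_i\to N_{i+1}$, with $S_i\in\mathcal S$.

By (2), the map $\mathbf 1\to\Psi^\circ(S_i^{(r)})$ is nonzero on $H^0$. Its component in some summand $\Theta^0=\mathbf 1$ is therefore a nonzero scalar, and so the map splits. ∎

## 7. Proof of Theorem C

For $A\le\Gamma$ put $G_A=G^\circ\rtimes A$. Coset representatives embed $G$ in the wreath product $G_A\wr S_{\Gamma/A}$. Since $\mathcal V$ is symmetric, this wreath product acts on $Y^{\otimes\Gamma/A}$ for any complex $Y$ of $G_A$-modules. This construction preserves quasi-isomorphisms, so it defines the non-additive *tensor induction* functor
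$$\mathrm N_A^\Gamma:D^b(G_A)\to D^b(G).$$
As for finite groups [Ev], regrouping the tensor factors gives the double coset formula. If $Y$ is restricted from $G$, then $\mathrm N_1^\Gamma Y$ is naturally $Y^{\otimes\Gamma}$, with the diagonal action combined with the permutation of factors through $G\to\Gamma$.

For an elementary abelian $p$-group $A$, let $\chi_A$ be the product of the Bocksteins of all nonzero elements of $H^1(A,\mathbb F_p)$. For trivial $A$ this product is $1$. The class $\chi_A$ is invariant under $\operatorname{Aut}A$ and restricts to zero on proper subgroups. Every homogeneous prime of $H^*(A,k)$ that contains $\chi_A$ comes from a proper subgroup. We also write $\chi_A$ for its inflation to $G_A$.

**Proposition 7.1.** *Suppose that $\Gamma$ is an elementary abelian $p$-group, possibly trivial. Let $\mathfrak p_1,\mathfrak p_2$ be primes of $D^b(G)$ with $\rho(\mathfrak p_1)=\rho(\mathfrak p_2)$, and suppose that this ideal does not contain $\chi_\Gamma$. Then $\mathfrak p_1=\mathfrak p_2$.*

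*Proof.* Every nonzero thick tensor ideal contains the perfect complexes. Modulo perfect complexes, every object of $D^b(G)$ is isomorphic to an object of $\operatorname{Rep}G$. So it suffices to show that each nonzero $X\in\operatorname{Rep}G$ lies in both primes or in neither. Fix $X$, and take $\Psi$, $r$ and $S_i$ as in §§5–6.

The $\mathfrak p_i$ define primes of $\mathcal T=D^b(G)[\chi_\Gamma^{-1}]$ with the same image under $\rho$. By the projection formula, objects induced from $G_A$ with $A\ne\Gamma$ are annihilated by $\chi_\Gamma$. They therefore vanish in $\mathcal T$.

Put $L=GL\times\Gamma$. Applying $\Psi$ to objects with $\Gamma$-action gives a tt-functor
$$D^b(L)=\operatorname{Fun}(B\Gamma,D^b(GL))\to\operatorname{Fun}(B\Gamma,D^b(G))=D^b(G\times\Gamma).$$
Restrict along the graph of $G\to\Gamma$, and then localize. We obtain $\widetilde\Psi:D^b(L)\to\mathcal T$ with $\widetilde\Psi(V)=X$.

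Let $GL_{(r)}$ be the $r$-th Frobenius kernel of $GL$. Put
$$\mathcal O=k\bigl[(GL/GL_{(r)})^\Gamma\bigr]=\operatorname{colim}_i\,(S_i^{(r)})^{\otimes\Gamma},$$
where $GL$ acts diagonally by translation and $\Gamma$ permutes the factors. Lemma 2.1 gives $\Phi:\mathcal K(\mathcal O)\to\operatorname{Perf}(R)$, where
$$R=\operatorname{colim}R_i,\qquad R_i=\mathrm N_1^\Gamma\Psi^\circ(S_i^{(r)}).$$

We check the hypotheses of Lemma 2.2 with $u=\Theta$. The map $\mathbf 1\to R_i$ is the image of a split monomorphism under the functor $\mathrm N_1^\Gamma$, so it splits. Write $\Psi^\circ(S_i^{(r)})=\bigoplus_{j\in J}\Theta^{a_j}$. Its tensor induction decomposes according to the $\Gamma$-orbits of functions $\Gamma\to J$. Nonconstant functions contribute objects induced from proper subgroups, which vanish in $\mathcal T$. The constant function $j$ contributes $\Theta^{a_j|\Gamma|}$, because $\Theta$ has trivial symmetry. So $R_i$ is a sum of powers of $\Theta$ in $\mathcal T$.

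Lemma 2.2 now gives lifts $\mathfrak q_1,\mathfrak q_2$ of the two primes to $\operatorname{Perf}(R)$ with $\rho(\mathfrak q_1)=\rho(\mathfrak q_2)$.

Consider the stack $\mathcal Y=[\operatorname{Spec}\mathcal O/L]$ and the affine scheme $Y_0=(GL/GL_{(r)})^{\Gamma\setminus\{1\}}$. The composite
$$Y_0\to[Y_0/GL_{(r)}]=[\operatorname{Spec}\mathcal O/GL]\to\mathcal Y$$
is a finite locally free cover. By (III), $\rho$ is injective for $\operatorname{Perf}(\mathcal Y)$. The full inclusion $\mathcal K(\mathcal O)\subset\operatorname{Perf}(\mathcal Y)$ induces a surjection on spectra and an isomorphism on cohomology rings. Hence $\rho$ is also injective for $\mathcal K(\mathcal O)$.

By naturality of $\rho$, it follows that $\Phi^{-1}\mathfrak q_1=\Phi^{-1}\mathfrak q_2$. Finally, $\Phi(\mathcal O\otimes V)=R\otimes X$. So $X\in\mathfrak p_i$ if and only if $\mathcal O\otimes V\in\Phi^{-1}\mathfrak q_i$, and this condition does not depend on $i$. ∎

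The last step is Quillen's argument [Q], using the Evens norm.

*Proof of Theorem C.* Let $\Gamma$ be arbitrary, and suppose that $\rho(\mathfrak p_1)=\rho(\mathfrak p_2)$. Let $\mathfrak a\subset H^*(\Gamma,k)$ be the preimage of this ideal under inflation. Choose $A\le\Gamma$ minimal such that $\mathfrak a$ comes from a homogeneous prime of $H^*(A,k)$. By Quillen's theorem, $A$ is an elementary abelian $p$-group.

The comparison map is bijective for finite groups [BCR]. Hence the preimage of $\mathfrak p_i$ in $D^b(\Gamma)$ comes from $D^b(A)$, and so $k[\Gamma/A]\notin\mathfrak p_i$. The right adjoint of restriction from $G$ to $G_A$ takes $\mathbf 1$ to $k[\Gamma/A]$. Therefore $\mathfrak p_i$ lifts to a prime $\mathfrak r_i$ of $D^b(G_A)$. By minimality of $A$, we have $\chi_A\notin\rho(\mathfrak r_i)$.

Let $N$ be the normalizer of $A$ in $\Gamma$. Let $\zeta\in H^*(G_A,\mathbf 1)$ be an $N$-invariant class of positive even degree. Put $\eta=\chi_A\zeta$, of degree $2d$. Apply $\mathrm N_A^\Gamma$ to the map $(1,\eta):\mathbf 1\to\mathbf 1\oplus\mathbf 1[2d]$. The target becomes the sum over $j$ of the permutation modules on $j$-element subsets of $\Gamma/A$, shifted by $2dj$. Composing with their augmentations gives an inhomogeneous class $\mathrm N_A^\Gamma(1+\eta)\in H^*(G,\mathbf 1)$.

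The double coset formula gives
$$\mathrm N_A^\Gamma(1+\eta)\big|_{G_A}=\prod_{AgA}\mathrm N_{A\cap gAg^{-1}}^A\Bigl(1+(g\eta)\big|_{G_{A\cap gAg^{-1}}}\Bigr)=(1+\eta)^{[N:A]}.$$
The second equality holds because $\chi_A$ vanishes on proper subgroups, so the factors with $g\notin N$ equal $1$. Taking the top homogeneous component, we see that $\eta^{[N:A]}$ is restricted from $G$.

Consequently $\eta\in\rho(\mathfrak r_1)$ if and only if $\eta\in\rho(\mathfrak r_2)$. Neither ideal contains $\chi_A$, so the same equivalence holds for $\zeta$. Thus the two ideals have the same intersection with $H^{\mathrm{even}}(G_A,\mathbf 1)^N$. They are therefore conjugate under the finite group $N$.

Replace $\mathfrak r_2$ by the corresponding conjugate, which still lifts $\mathfrak p_2$. Now $\rho(\mathfrak r_1)=\rho(\mathfrak r_2)$. Proposition 7.1, applied to $G_A$, gives $\mathfrak r_1=\mathfrak r_2$. Hence $\mathfrak p_1=\mathfrak p_2$. ∎

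By §3, this completes the proofs of Theorems A and B.
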